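\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\MT}{\mathrm{MTSO}(2)}
\newcommand{\bb}{\mathrm{B}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
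\newtheorem{nota}[thm]{Notation}
\newtheorem{conv}[thm]{Convention}

\title{Stable cohomology of mapping class groups with coefficients in functions and forms on representation varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the cohomology of mapping class groups of large genus with coefficients in the regular functions, and in the algebraic differential forms, on the variety of representations of a surface group in a reductive group. For functions, only the Mumford classes appear. We deduce that the character variety of a simply connected simple group has, in large genus, at most one quantization that is equivariant under the mapping class group, up to a change of parameter.

The proof expresses these cohomology groups through Ext groups between functors on commutative algebras. It uses the ergodicity theorem of Pickrell and Xia, a stability criterion in the manner of Ellenberg, Venkatesh and Westerland, the Madsen--Weiss theorem with a background space, and Bott's computation of the Hodge cohomology of a classifying space.
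\end{abstract}

\noindent{\em MSC 2020:} 57K20, 20J06, 14M35 (18G15, 53D55, 55P47).

\smallskip
\noindent{\em Keywords:} mapping class groups, character varieties, stable cohomology, functor cohomology, group completion, skein algebras.

\section*{Introduction}

Let $\Gamma_g$ and $\Gamma_{g,1}$ be the mapping class groups of the closed oriented surface $\Sigma_g$ of genus $g$ and of the surface with one boundary circle. Their cohomology with constant coefficients is known for large $g$, by the theorems of J.~Harer \cite{Har} and of I.~Madsen and M.~Weiss \cite{MW}. We consider here the infinite-dimensional coefficients that come from their action on varieties of representations of the fundamental group. J.~E.~Andersen and R.~Villemoes \cite{AV} took up the computation of these groups in connection with the problem of the uniqueness of an invariant quantization of the character variety (see \cite{And}). They obtained the vanishing of $H^1$ for regular functions and the group $SL_2$. To our knowledge, higher degrees and groups of higher rank have remained open. We carry out the computation in all degrees in a stable range, and we settle the algebraic form of the uniqueness problem in large genus.

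Throughout, $G$ is a connected complex reductive group of dimension $d$ whose derived group $G'$ is simply connected, for instance $GL_n$, $SL_n$ or $Sp_{2n}$. We put
\[R_g=G^{2g},\qquad S_g=\Hom(\pi_1\Sigma_g,G)=\mu^{-1}(1),\qquad X_g=\Spec\OO(S_g)^G,\]
where $\mu:R_g\to G'$ is the product of commutators. The group $\Gamma_{g,1}$ acts on $R_g$ and preserves $\mu$, and $\Gamma_g$ acts on the character variety $X_g$.

\subsubsection*{Cohomological computations}

Our first result is Corollaries~\ref{cor-R} and~\ref{cor-X} in the text. The first of its two ranges does not depend on $G$.

\begin{thi}\label{thi1}
The natural map
\[H^q(\Gamma_{g,1};\C)\otimes\OO(G')\to H^q(\Gamma_{g,1};\OO(R_g))\]
is bijective for $g\geq 4q+5$. The map $H^q(\Gamma_g;\C)\to H^q(\Gamma_g;\OO(X_g))$ is bijective for $g\geq 4(q+d)+5$.
\end{thi}

The second (Theorem~\ref{th-def}) concerns formal deformations of the associative algebra $\OO(X_g)$ together with its action of $\Gamma_g$.

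\begin{thi}\label{thi2}
Suppose that $G$ is simple and that $g\geq 4d+13$. If an equivariant deformation of $\OO(X_g)$ is noncommutative to first order, then every equivariant deformation is obtained from it by a unique change of parameter, up to a unique isomorphism. For $G=SL_2$, the Kauffman bracket skein algebra of $\Sigma_g$ is thus the universal equivariant deformation.
\end{thi}

\subsubsection*{Hodge cohomology}

Both results come from a computation for differential forms of all degrees. Write $\g$ for the Lie algebra of $G$ and $I^j=\Sym^j(\g^*)^G$ for the invariant polynomials of degree $j$. The following is Theorem~\ref{th-main}.

\begin{thi}\label{thi3}
In the bidegrees $(p,q)$ such that $g\geq 4(p+q+d)+5$, the algebra $\bigoplus_{p,q}H^q(\Gamma_{g,1};\Omega^p(S_g))$ is a polynomial algebra on classes
\[\kappa_i(c)\in H^{j+2i-2}(\Gamma_{g,1};\Omega^j(S_g)),\]
where $i,j\geq0$, $i+j\geq 2$ and $c$ runs through a basis of $I^j$.
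\end{thi}

The classes with $j=0$ correspond to the Mumford classes, and those with $(i,j)=(0,2)$ to W.~Goldman's symplectic forms \cite{Gol}.

To prove this, we regard $S_g$ as the functor $A\mapsto\Hom(\pi_1\Sigma_g,G(A))$ on commutative algebras. For each $A$, surfaces mapping to the classifying space of the {\em discrete} group $G(A)$ form a monoid, whose group completion is a known infinite loop space. We do not need the homology of any one of these spaces. We only need Ext groups from the functor that they define to the functor $A\mapsto\Omega^p_A$, and these reduce to the Hodge cohomology of $\bb G$. The two points to be established are that the cohomology stabilises, and that group completion does not change its stable value.

\subsubsection*{Organisation of the article}

Part~\ref{p1} derives the results above from Theorem~\ref{th-stab}, Proposition~\ref{pr-hopf} and Theorem~\ref{th-ext}. Section~\ref{s1} fixes notation, Section~\ref{s2} contains the main computation, Section~\ref{s3} treats boundary conditions and closed surfaces, and Section~\ref{s4} treats deformations.

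Part~\ref{p2} proves the first two of the admitted statements, by an abstract criterion (Section~\ref{s5}) which is then applied to representation varieties (Section~\ref{s6}). Part~\ref{p3} proves the third. Section~\ref{s7} describes the cohomology of certain functors with values in infinite loop spaces, and Section~\ref{s8} deals with group completion.

\subsubsection*{Links with other work}

The closest earlier result is that of \cite{AV}, which rests on the basis of $\OO(X_g)$ given by multicurves when $G=SL_2$. It holds in every genus $g\geq2$, so we recover it only in large genus. Andersen and Villemoes \cite{AV2} also proved the vanishing of $H^1$ for smooth and square-integrable functions on the $U(1)$ moduli space. We prove nothing about smooth functions.

Stable cohomology with coefficients in tensor powers of $H^1(\Sigma_g)$ was determined by E.~Looijenga \cite{Loo} and N.~Kawazumi \cite{Kaw}. For $G=\C^\times$, the translation-invariant forms on $S_g$ give a direct summand $\Lambda^*H^1(\Sigma_g)$ of our coefficients, and the generators in Theorem~\ref{thi3} match Kawazumi's twisted Mumford classes. Surfaces in a simply connected background space were studied by R.~Cohen and Madsen \cite{CM}, and O.~Randal-Williams \cite{RW} varies the background space to compute twisted cohomology. For automorphism groups of free groups, A.~Djament \cite{Dja} reduces twisted homology to functor homology by means of an infinite loop space depending functorially on a group, a technique that we use here in another form. For finite groups in place of $G$, stability in the genus is treated in \cite{Put,CLP}, and the stable value is the subject of \cite[Conjecture~11.5.1]{LL}.

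The criterion of Section~\ref{s5} is a version of the argument of J.~Ellenberg, A.~Venkatesh and C.~Westerland \cite{EVW}, in the form given by Randal-Williams \cite{RWB}. Section~\ref{s7} follows L.~Breen's use of iterated deloopings to compute Ext groups \cite{Bre}, and Section~\ref{s8} adapts the group completion argument of D.~McDuff and G.~Segal \cite{MS}.

\part{Stable cohomology}\label{p1}

\section{Notation and background}\label{s1}

Vector spaces, algebras and unmarked tensor products are over $\C$. We write $\Omega^p$ for K\"ahler forms, and call $p$ the {\em weight}. Unless stated otherwise, $\Omega^\bullet$ has zero differential.

\paragraph*{Mapping class groups}
Let $F_g$ be the free group on $a_1,b_1,\dots,a_g,b_g$ and let $\zeta_g=\prod_i[a_i,b_i]$. We identify $\Gamma_{g,1}$ with the stabiliser of $\zeta_g$ in $\mathrm{Aut}(F_g)$, and $R_g$ with $\Hom(F_g,G)$. The group $\Gamma_{g,1}$ is of type $FP_\infty$. Its cohomology therefore commutes with direct sums of coefficients and satisfies the K\"unneth formula.

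Juxtaposition of handles gives associative maps $\Gamma_{g,1}\times\Gamma_{h,1}\to\Gamma_{g+h,1}$, equivariant isomorphisms $R_g\times R_h\simeq R_{g+h}$ and embeddings $S_g\times S_h\to S_{g+h}$. Let $\sigma\in S_1$ be the trivial representation. Juxtaposing $\sigma$ on the right defines the {\em restriction}
\[H^q(\Gamma_{g+1,1};\Omega^p(R_{g+1}))\to H^q(\Gamma_{g,1};\Omega^p(R_g)),\]
and likewise for $S_g$.

\begin{lm}\label{lm-central}
Juxtaposing $\sigma$ on the left induces the same maps in cohomology.
\end{lm}

\begin{proof}
Put $z=[a_1,b_1]$. Let $\beta$ be the automorphism of $F_{g+1}$ sending $a_{g+1},b_{g+1}$ to $a_1,b_1$, and $a_i,b_i$ to $za_{i+1}z^{-1},zb_{i+1}z^{-1}$ for $i\leq g$. It fixes $\zeta_{g+1}$, it satisfies $\beta\circ(\gamma\times1)=(1\times\gamma)\circ\beta$ for $\gamma\in\Gamma_{g,1}$, and $(\sigma,\rho)\circ\beta=(\rho,\sigma)$. The two maps thus differ by the action of an element of $\Gamma_{g+1,1}$ on the cohomology of this group, which is trivial.
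\end{proof}

\paragraph*{Representation varieties}
A representation is {\em good} if its image lies in no proper parabolic subgroup and its centraliser is the centre of $G$. Good representations form an open subset $S_g^\circ$ of $S_g$. It is a principal bundle, under the adjoint group of $G$, over an open subset $U_g$ of $X_g$ (see \cite{Sik}). We recall the proof of the following standard facts.

\begin{lm}\label{lm-geom}
Let $g\geq2$.
\begin{enumerate}
\item The map $\mu$ is faithfully flat and its fibres are irreducible. In particular, $S_g$ is a local complete intersection.
\item The map $\mu$ is smooth along $S_g^\circ$, and $S_g\setminus S_g^\circ$ has codimension at least $2g-2d$ in $S_g$.
\end{enumerate}
\end{lm}

\begin{proof}
For the first point, a finite covering reduces us to $G=G'$. By Frobenius's formula, a fibre of $\mu$ for the finite group $H=G(\mathbb{F}_r)$ has $|H|^{2g-1}(1+\epsilon)$ elements, with $|\epsilon|\leq\sum_{\chi\neq1}\chi(1)^{-2}$. This sum tends to $0$ as $r\to\infty$ \cite[Theorem~1.1]{LS}. By the Lang--Weil estimates, each geometric fibre has dimension $(2g-1)d$ and a single component of this dimension. This passes to $\C$ by constructibility. No component can have smaller dimension, and a map between smooth varieties with fibres of the expected dimension is flat.

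The cokernel of $d\mu$ at $\rho\in S_g$ is dual to the space of invariants of $\rho$ in the Lie algebra $\g'$ of $G'$ \cite{Gol}, which is zero if $\rho$ is good. If $\rho$ is not good, its image lies in a proper parabolic subgroup or in the centraliser of a noncentral element. These subgroups have dimension at most $d-1$ and move in families of dimension at most $d$. Hence $S_g\setminus S_g^\circ$ has dimension at most $2g(d-1)+d$, whereas $\dim S_g\geq(2g-1)d$.
\end{proof}

Left-invariant forms identify the algebra $\Omega^\bullet(G')$ with $\OO(G')\otimes\Lambda^\bullet(\g'^*)$. Choose a resolution $P_*$, of length at most $d$, of the residue field of $G'$ at $1$ by finitely generated projective $\OO(G')$-modules. Tensor it with the Koszul resolution of $\C$ over the exterior algebra, and extend scalars along $\mu^*$. In weight $p$ we obtain a complex $K^p_g$ of $\Gamma_{g,1}$-modules, compatible with restriction, whose terms are
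\begin{equation}\label{eq-K}
\Omega^{p-b}(R_g)\otimes_{\OO(G')}P_a\otimes\Sym^b(\g'^*)\qquad(0\leq a\leq d,\ 0\leq b\leq p)
\end{equation}
in homological degree $a+b$.

\begin{lm}\label{lm-res}
Let $g\geq2$. If $p\leq 2g-2d$, then $K^p_g$ is a resolution of $\Omega^p(S_g)$. If $j+p\leq 2g-2d-2$, then $H^j(S_g;\Omega^p)\to H^j(S_g^\circ;\Omega^p)$ is bijective.
\end{lm}

\begin{proof}
Since $\mu$ is flat, $K_g^p$ is quasi-isomorphic to a complex of free $\OO(S_g)$-modules of length $p$, with terms $\Omega^{p-b}(R_g)|_{S_g}\otimes\Sym^b(\g'^*)$. Its $H_0$ is $\Omega^p(S_g)$, and it is exact in positive degrees wherever $\mu$ is smooth. The scheme $S_g$ is Cohen--Macaulay, so the acyclicity lemma of Peskine and Szpiro shows that the complex is a resolution. The depth of $\Omega^p(S_g)$ along $S_g\setminus S_g^\circ$ is then at least $2g-2d-p$, which gives the second assertion.
\end{proof}

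\paragraph*{Functor categories and prestacks}
Let $\mathbf{Alg}$ be a skeleton of the category of finitely generated commutative algebras. Ext groups are taken in the derived category of functors from $\mathbf{Alg}$ to vector spaces. A {\em prestack} is a functor from $\mathbf{Alg}$ to spaces. Limits and colimits of prestacks are homotopy limits and colimits. We put
\[\HH^{p,q}(Y)=\Ext^q(C_*(Y;\C),\Omega^p),\qquad \HH(Y)=\bigoplus_{p,q}\HH^{p,q}(Y).\]
This is a graded-commutative algebra for the total degree $p+q$. If a discrete group $\Gamma$ acts on an affine scheme $Y$, Yoneda's lemma gives
\[\HH^{p,q}(Y_{h\Gamma})=H^q(\Gamma;\Omega^p(Y)).\]
The prestack $\bb G:A\mapsto\bb(G(A))$ is the realisation of the nerve of $G$. By Bott's theorem \cite{Bott}, in the algebraic form given in \cite[\S2]{Tot},
\begin{equation}\label{eq-bott}
\HH^{p,p}(\bb G)=I^p,\qquad \HH^{p,q}(\bb G)=0\quad\text{for }p\neq q,
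\end{equation}
naturally in the reductive group $G$.

Finally, $\Omega^p$ is a Zariski sheaf with no higher cohomology on any affine scheme. Consequently, $\Ext^*(-,\Omega^p)$ inverts every morphism of functors that becomes an isomorphism after Zariski sheafification.

\section{Main results}\label{s2}

The next two statements are proved in Part~\ref{p2}.

\begin{thm}\label{th-stab}
\begin{enumerate}
\item Restriction $H^q(\Gamma_{g+1,1};\Omega^p(R_{g+1}))\to H^q(\Gamma_{g,1};\Omega^p(R_g))$ is bijective for $g\geq4(p+q)+5$.
\item Restriction $H^q(\Gamma_{g+1,1};\Omega^p(S_{g+1}))\to H^q(\Gamma_{g,1};\Omega^p(S_g))$ is bijective for $g\geq4(p+q+d)+5$.
\end{enumerate}
\end{thm}

\begin{pr}\label{pr-hopf}
For $g\geq4q+5$, the morphism of $\OO(G')$-modules
\[H^q(\Gamma_{g,1};\C)\otimes\OO(G')\to H^q(\Gamma_{g,1};\OO(R_g))\]
is isomorphic to $u\otimes\mathrm{id}_{\OO(G')}$ for some linear map $u$ of vector spaces. In particular, its target is free.
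\end{pr}

\begin{cor}\label{cor-bc}
Let $g\geq4(q+d)+5$. For every $\OO(G')$-module $N$, the natural map
\[H^q(\Gamma_{g,1};\OO(R_g))\otimes_{\OO(G')}N\to H^q(\Gamma_{g,1};\OO(R_g)\otimes_{\OO(G')}N)\]
is bijective.
\end{cor}

\begin{proof}
Resolve $N$ by projective modules, in length at most $d$. Since $\mu$ is flat, this gives a spectral sequence in which the groups $\Tor_a^{\OO(G')}(H^{q+a}(\Gamma_{g,1};\OO(R_g)),N)$ converge to the right-hand side. The cohomology modules of degree at most $q+d$ are free by Proposition~\ref{pr-hopf}. So only $a=0$ contributes, and that term meets no differential.
\end{proof}

Let $\MT$ be the Madsen--Tillmann spectrum, that is, the Thom spectrum of the negative of the universal bundle over $\bb SO(2)$. We have $\pi_0\MT\simeq\Z$, and the rational homology of $\MT$ has rank one in the degrees $2i-2$, for $i\geq0$, and vanishes in other degrees.

\begin{nota}
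We write $\HH_{st}^{p,q}$ for the stable value of $H^q(\Gamma_{g,1};\Omega^p(S_g))$, and $\HH_{st}$ for the resulting bigraded algebra. We let $\mathbf{z}$ be the functor from $\mathbf{Alg}$ to connective spectra given by
\[\mathbf{z}(A)=\mathrm{fibre}\big(\tau_{\geq0}(\MT\wedge\bb G(A)_+)\to H\pi_0\MT\big).\]
For a functor $\mathbf{e}$ with values in spectra, we write $W^{p,q}(\mathbf{e})=\Ext^q(\mathbf{e}\otimes\C,\Omega^p)$.
\end{nota}

Part~\ref{p3} is devoted to the following theorem.

\begin{thm}\label{th-ext}
The bigraded algebra $\HH_{st}$ is the free graded-commutative algebra on $W(\mathbf{z})$.
\end{thm}

It remains to compute these Ext groups.

\begin{thm}\label{th-main}
The bigraded space $W(\mathbf{z})$ is the sum, over $i,j\geq0$ with $i+j\geq2$, of a copy of $I^j$ in bidegree $(j,j+2i-2)$. Hence $\HH_{st}$ is the polynomial algebra on this space.
\end{thm}

\begin{proof}
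Write $C=C_*(\bb G;\C)$, and $\widetilde C$ for the reduced chains. The rational splitting of $\MT$ gives
\[\mathbf{z}\otimes\C\simeq(\tau_{\geq2}C)[-2]\oplus\widetilde C\oplus\bigoplus_{i\geq2}C[2i-2].\]
By \eqref{eq-bott}, all summands but the first contribute the stated terms with $i\geq1$.

For the first summand, we use the triangle $\tau_{\geq2}C\to\widetilde C\to H_1(C)[1]$. Let $T$ be the torus $G/G'$. The projection $G\to T$ has a section. If $A$ is a local algebra, then $G'(A)$ is generated by its root subgroups, because $G'$ is simply connected. Each root element is a commutator with an element of a maximal torus of $G'(\C)$, so $G'(A)$ is perfect. Thus $H_1(C)\to T(-)\otimes_\Z\C$ becomes an isomorphism after Zariski sheafification.

By Corollary~\ref{cor-torus} below, $\Ext^*(T(-)\otimes_\Z\C[1],\Omega^\bullet)$ maps isomorphically onto $\HH^{1,1}(\bb T)=I^1$. The long exact sequence of the triangle therefore identifies $\Ext^*(\tau_{\geq2}C,\Omega^\bullet)$ with $\bigoplus_{j\geq2}I^j$. This gives the terms with $i=0$. All the generators have even total degree, so the last assertion follows from Theorem~\ref{th-ext}.
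\end{proof}

Theorem~\ref{thi3} follows from this and Theorem~\ref{th-stab}. In weight zero we obtain:

\begin{cor}\label{cor-S}
The map $H^q(\Gamma_{g,1};\C)\to H^q(\Gamma_{g,1};\OO(S_g))$ is bijective for $g\geq4(q+d)+5$.
\end{cor}

\begin{proof}
Evaluation at the trivial representation gives a retraction. The weight zero part of $\HH_{st}$ has finite dimension in each degree, and this dimension is the same for $G$ as for the trivial group.
\end{proof}

\section{Boundary conditions and closed surfaces}\label{s3}

\paragraph*{Boundary conditions}
We first allow the holonomy around the boundary to vary.

\begin{cor}\label{cor-R}
The map of Proposition~\ref{pr-hopf} is bijective for $g\geq4q+5$. For every closed subscheme $Y$ of $G'$ and $g\geq4(q+d)+5$, we have
\[H^q(\Gamma_{g,1};\OO(\mu^{-1}Y))\simeq H^q(\Gamma_{g,1};\C)\otimes\OO(Y).\]
\end{cor}

\begin{proof}
By Theorem~\ref{th-stab}, applied to $G$ and to the trivial group, it is enough to prove the first assertion for large $g$. Corollary~\ref{cor-bc}, for the residue field at $1$, then identifies $u$ with the isomorphism of Corollary~\ref{cor-S}. The second assertion follows by taking $N=\OO(Y)$ in Corollary~\ref{cor-bc}.
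\end{proof}

\paragraph*{Closed surfaces}
Let $\Gamma_{g,*}$ be the mapping class group of $\Sigma_g$ with a marked point. It is the quotient of $\Gamma_{g,1}$ by a central infinite cyclic subgroup. We write $e\in H^2(\Gamma_{g,*};\C)$ for the Euler class.

\begin{cor}\label{cor-X}
The map $H^q(\Gamma_g;\C)\to H^q(\Gamma_g;\OO(X_g))$ is bijective for $g\geq4(q+d)+5$.
\end{cor}

\begin{proof}
Write $\OO(X_g)=\C\oplus N$, where $N$ is the ideal of the trivial representation. Since $G$ is reductive, $N$ is a direct summand of the $\Gamma_{g,1}$-module $\OO(S_g)/\C$. Hence $H^q(\Gamma_{g,1};N)=0$ in the stated range. The Gysin sequence
\[H^{q-2}(\Gamma_{g,*};N)\xrightarrow{e}H^q(\Gamma_{g,*};N)\to H^q(\Gamma_{g,1};N)\]
gives the same vanishing for $\Gamma_{g,*}$, by induction on $q$. Finally, $H^q(\Gamma_g;N)$ embeds in $H^q(\Gamma_{g,*};N)$: pulling back, multiplying by $e$ and integrating over $\Sigma_g$ is multiplication by $2-2g$.
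\end{proof}

This completes the proof of Theorem~\ref{thi1}. For $G=SL_2$, the multicurves form a basis of $\OO(X_g)$, and also of the Kauffman bracket skein algebra at any nonzero complex parameter \cite{BFK,PS}. These algebras are thus isomorphic as $\Gamma_g$-modules. For $g\geq4q+17$, they all have the same $H^q$ as the trivial module.

\section{Invariant forms and deformations}\label{s4}

\begin{conv}
In this section $G$ is simple and $g\geq4d+13$.
\end{conv}

By Lemma~\ref{lm-geom} and Serre's criterion, $S_g$ is normal, and so is $X_g$. The open subset $U_g$ is smooth of dimension $(2g-2)d$. Its complement has dimension at most $2g(d-1)+d$, hence codimension at least $2$. Thus $\OO(U_g)=\OO(X_g)$. Goldman's form $\omega$ is a $\Gamma_g$-invariant algebraic symplectic form on $U_g$ \cite{Gol,Sik}.

\begin{pr}\label{pr-rigid}
\begin{enumerate}
\item On $U_g$, every $\Gamma_g$-invariant vector field is zero, and the invariant bivector fields form a space of dimension one.
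\item Every $\Gamma_g$-equivariant torsor under the tangent sheaf of $U_g$ has an invariant section.
\end{enumerate}
\end{pr}

\begin{proof}
We use $\omega$ to replace polyvector fields by forms. By Lemma~\ref{lm-res}, an invariant $p$-form on $U_g$ with $p\leq2$ pulls back to an element of $H^0(\Gamma_{g,1};\Omega^p(S_g))$. Since $I^1=0$ and $\dim I^2=1$, Theorem~\ref{thi3} shows that this space is zero for $p=1$ and has dimension one for $p=2$. This proves the first point.

For the second, it suffices to show that the equivariant cohomology group $H^1_{\Gamma_{g,1}}(U_g;\Omega^1)$ vanishes. The principal bundle $\pi:S_g^\circ\to U_g$ gives an exact sequence of equivariant sheaves
\[0\to\Omega^1\to(\pi_*\Omega^1)^G\to(\pi_*\OO\otimes\g^*)^G\to0.\]
By Lemma~\ref{lm-res} and Corollary~\ref{cor-S}, the equivariant $H^0$ of the last sheaf is $(\g^*)^G=0$. The middle sheaf has vanishing $H^1$ on $U_g$, by Lemma~\ref{lm-res}. Its equivariant $H^1$ is therefore $H^1(\Gamma_{g,1};\Omega^1(S_g)^G)$. This is a direct summand of $H^1(\Gamma_{g,1};\Omega^1(S_g))$, which is zero by Theorem~\ref{thi3}.
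\end{proof}

Put $\OO=\OO(X_g)$. An {\em equivariant deformation} of $\OO$ is a topologically free associative unital $\C[[\hbar]]$-algebra $\Q$, with an action of $\Gamma_g$ by $\C[[\hbar]]$-algebra automorphisms and an equivariant isomorphism of algebras $\Q/\hbar\simeq\OO$. Isomorphisms of deformations are required to be equivariant and to induce the identity of $\OO$. The commutator of $\Q$, divided by $\hbar$, induces a Poisson bracket on $\OO$. For $\varphi\in\hbar\C[[\hbar]]$, let $\Q_\varphi$ be the deformation obtained by the base change $\hbar\mapsto\varphi$.

\begin{thm}\label{th-def}
Let $\Q$ and $\Q'$ be equivariant deformations of $\OO$, and assume that the Poisson bracket of $\Q$ is nonzero. There is a unique pair consisting of $\varphi\in\hbar\C[[\hbar]]$ and an isomorphism $\Q'\simeq\Q_\varphi$.
\end{thm}

\begin{proof}
We show that such a pair modulo $\hbar^n$, where $n\geq1$, lifts uniquely modulo $\hbar^{n+1}$. Choose a lift of $\varphi$. Let $L$ be the fibre product of $\Q'/\hbar^{n+1}$ and $\Q_\varphi/\hbar^{n+1}$ over their common reduction modulo $\hbar^n$. The kernel of the map from $L$ to this reduction is $\OO\oplus\OO$, and $\hbar L$ meets it in the diagonal. So $E=L/\hbar L$ is an equivariant square-zero extension
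\[0\to\OO\to E\to\OO\to0.\]
Passing to graphs identifies the lifts of the given isomorphism with the equivariant algebra sections of $E\to\OO$.

The commutator of $E$ is an invariant skew biderivation of $\OO$. By Proposition~\ref{pr-rigid}, it is a multiple of the bracket of $\Q$. Adding $t\hbar^n$ to $\varphi$ changes it by $\pm t$ times this bracket. Hence exactly one lift of $\varphi$ makes $E$ commutative. No other lift can work, since an extension with a section is commutative.

Fix this lift, and regard $E$ as a sheaf of algebras on $X_g$. Over the smooth variety $U_g$, the local algebra sections of $E\to\OO$ form an equivariant torsor under the tangent sheaf. By Proposition~\ref{pr-rigid}, there is exactly one invariant section over $U_g$. Since $\OO(U_g)=\OO$, the map $E\to H^0(U_g;E)$ is bijective. Taking global sections gives the required section of $E\to\OO$, and it is unique.
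\end{proof}

For $G=SL_2$, the $\hbar$-adic Kauffman bracket skein algebra is an equivariant deformation of $\OO$ whose bracket is a nonzero multiple of Goldman's \cite{BFK,PS}. Theorem~\ref{thi2} follows.

\part{Cohomological stability}\label{p2}

\section{A stability criterion}\label{s5}

\begin{conv}
In this section $\V$ is an abelian symmetric monoidal category with unit $\one$, whose tensor product is exact in each variable. Modules and algebras carry a {\em genus} grading by $\mathbb{N}$, and chain complexes are concentrated in nonnegative degrees.
\end{conv}

Let $\DD=(\DD_g)_{g\geq0}$ be a differential graded algebra in $\V$ with $\DD_0=\one$. The objects $\Tor^{\DD}_n(\one,-)$ are defined by the reduced bar construction, which has finitely many columns in each genus.

\begin{pr}\label{pr-crit}
Let $\sigma:\one\to\DD_1$ be a cycle of degree zero, and let $N_g$ be the cone of right multiplication $\sigma:\DD_{g-1}\to\DD_g$. Assume that
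\begin{enumerate}
\item $\Tor_n^{\DD}(\one,\one)$ vanishes in every genus $g>n$;
\item left and right multiplication by $\sigma$ agree on $H_*(\DD)$;
\item $\sigma:H_0(\DD_{g-1})\to H_0(\DD_g)$ is an epimorphism for $g\geq2$.
\end{enumerate}
Then $H_n(N_g)=0$ for $g\geq4n+2$.
\end{pr}

\begin{proof}
The cone $N$ is a left $\DD$-module, and $\Tor^\DD_*(\one,N)$ is concentrated in genus at most $1$. Put $D=H_0(\DD)$. By the second assumption, $\sigma$ annihilates the kernel and the cokernel of right multiplication by $\sigma$ on $H_*(\DD)$. Hence $\sigma^2$ annihilates $H_*(N)$. By the third assumption, $D_h=D_{h-2}\sigma^2$ for $h\geq3$, so $D_h$ annihilates $H_*(N)$ for $h\geq3$.

We argue by induction on $n$. The case $n=0$ is the third assumption. For $n\geq1$, the truncation $N\to\tau_{<n}N$ gives an exact sequence
\[\Tor^\DD_{n+1}(\one,\tau_{<n}N)\to\one\otimes_DH_n(N)\to\Tor_n^\DD(\one,N).\]
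Filter $\tau_{<n}N$ by its truncations and then by genus. By induction, it is a finite iterated extension of trivial modules, each concentrated in one degree $j<n$ and one genus $h\leq4j+1$. By the first assumption, $\Tor_{n+1}$ of such a module vanishes in genus greater than $h+n+1-j$, and this number is at most $4n-1$. Therefore the $D$-module $H_n(N)$ is generated in genus at most $4n-1$. As it is annihilated by $D_h$ for $h\geq3$, it vanishes in genus greater than $4n+1$.
\end{proof}

\section{Application to representation varieties}\label{s6}

\subsection{Invariant functions}

\begin{pr}\label{pr-inv}
For $g\geq2$, the map $\mu^*:\OO(G')\to\OO(R_g)^{\Gamma_{g,1}}$ is bijective.
\end{pr}

\begin{proof}
Let $K$ be a maximal compact subgroup of $G$, let $K'=K\cap G'$, and let $\mu_K:K^{2g}\to K'$ be the restriction of $\mu$. We use the theorem of Pickrell and Xia \cite{PX}: in genus at least $2$, the mapping class group acts ergodically on each component of the moduli space of representations in $K$ with prescribed boundary conjugacy class.

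Let $f$ be an invariant regular function. Almost every $x\in K'$ is a regular value of $\mu_K$ and generates a dense subgroup of its centraliser in $K'$. The boundary Dehn twist acts on $\mu_K^{-1}(x)$ as conjugation by $x^{\pm1}$. For such an $x$, the restriction of $f$ to $\mu_K^{-1}(x)$ therefore descends to the moduli space for the conjugacy class of $x$. It is continuous and invariant, hence locally constant.

Thus $df$ vanishes on $\ker d\mu$ at almost every point of $K^{2g}$, and these points are Zariski dense in $R_g$. So $f$ is algebraic over the function field of $G'$. By Lemma~\ref{lm-geom} the fibres of $\mu$ are irreducible, so $f$ belongs to this field. It is regular on $G'$ by faithful flatness.
\end{proof}

\subsection{Proof of Theorem~\ref{th-stab}}

The coefficients $\Omega^\bullet(R_g)$ form a coalgebra of infinite dimension, so we dualise formally. Let $\V$ be the ind-completion of the opposite of the category of vector spaces of countable dimension. It is abelian, it has exact direct sums, and its tensor product is exact. Write $V^\vee$ for the object corresponding to a vector space $V$. Thus $(V\otimes V')^\vee=V^\vee\otimes V'^\vee$.

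Let $\Phi_g=\Omega^\bullet(R_g)^\vee$, with $p$-forms in homological degree $p$ and zero differential. We have associative equivariant isomorphisms $\Phi_g\otimes\Phi_h\simeq\Phi_{g+h}$. The shuffle product makes the normalised bar complexes
\[\DD_g=C_*(\Gamma_{g,1};\Phi_g)\]
into a differential graded algebra in $\V$. Computing with a free resolution of finite type gives
\[H_n(\DD_g)=\bigoplus_{p+q=n}H^q(\Gamma_{g,1};\Omega^p(R_g))^\vee.\]
The trivial representation defines $\sigma$, and multiplication by $\sigma$ is dual to restriction. We check the assumptions of Proposition~\ref{pr-crit}.

For $g\geq1$, let $T_g$ be the semisimplicial set whose $(r-2)$-simplices are
\[\coprod_{g_1+\dots+g_r=g,\ g_i>0}\Gamma_{g,1}/(\Gamma_{g_1,1}\times\dots\times\Gamma_{g_r,1}),\]
with faces given by merging adjacent factors. This is the $E_1$-splitting complex of Galatius, Kupers and Randal-Williams, who prove that it is $(g-3)$-connected \cite[\S\S3--4]{GKRW}. The Eilenberg--Zilber theorem and Shapiro's lemma identify the genus $g$ part of the reduced bar construction of $\DD$, up to quasi-isomorphism, with
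\[C_*\big(\Gamma_{g,1};\widetilde C_*(T_g;\C)[2]\otimes\Phi_g\big).\]
Its homology vanishes in degrees less than $g$, which is the first assumption.

The second assumption is Lemma~\ref{lm-central}. The third says that restriction from genus $g$ to genus $g-1$ is injective on invariant functions when $g\geq2$. This follows from Proposition~\ref{pr-inv}, because $\mu$ is dominant already in genus one.

We conclude that the homotopy fibre of restriction from genus $g+1$ to genus $g$, for the coefficients $\Omega^p(R_\bullet)$, has no cohomology in degree $q$ when $g\geq4(p+q)+1$. Applying this in degrees $q$ and $q+1$ proves the first assertion of the theorem.

For the second, resolve $\Omega^p(S_g)$ and $\Omega^p(S_{g+1})$ by Lemma~\ref{lm-res}. The term \eqref{eq-K} is, compatibly with restriction, a direct summand of a finite sum of copies of $\Omega^{p-b}(R_g)$. It contributes to degree $q$ through its cohomology in degree $q+a+b$, and
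\[(p-b)+(q+a+b)\leq p+q+d.\]
Hence for $g\geq4(p+q+d)+5$, the homotopy fibre of restriction for $\Omega^p(S_\bullet)$ has no cohomology in degrees $q$ and $q+1$.\qed

\subsection{Proof of Proposition~\ref{pr-hopf}}

Let $H$ be the stable value of $H^q(\Gamma_{g,1};\OO(R_g))$. Restrict from $\Gamma_{g+h,1}$ to $\Gamma_{g,1}\times\Gamma_{h,1}$, and take the K\"unneth component of degree $(q,0)$. By Proposition~\ref{pr-inv}, this gives a map
\[\Delta:H\to H\otimes\OO(G').\]
It does not depend on $h\geq2$, as one sees by restricting on the right. It does not depend on $g\geq4q+5$, as one sees by restricting on the left and using Lemma~\ref{lm-central}.

Since $\mu(\rho,\rho')=\mu(\rho)\mu(\rho')$, the map $\Delta$ for $q=0$ is the coproduct of $\OO(G')$. In general, $\Delta$ is coassociative because juxtaposition is associative. It is counital because evaluation at the trivial representation in the second factor is an iterated restriction. Finally, $\Delta(fx)=\Delta(f)\Delta(x)$ for $f\in\OO(G')$ and $x\in H$.

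Thus $H$ is a Hopf module over $\OO(G')$. Classes with constant coefficients satisfy $\Delta(x)=x\otimes1$, so the map in the statement is a morphism of Hopf modules. By the fundamental theorem on Hopf modules \cite[Theorem~4.1.1]{Swe}, the functor $-\otimes\OO(G')$ is an equivalence from vector spaces to Hopf modules.\qed

\medskip

Proposition~\ref{pr-inv} and Corollary~\ref{cor-bc} now give
\begin{equation}\label{eq-const}
\OO(S_g)^{\Gamma_{g,1}}=\C\qquad\text{for }g\geq4d+5.
\end{equation}

\part{Functors with values in infinite loop spaces}\label{p3}

We now prove Theorem~\ref{th-ext}. Section~\ref{s7} uses only the definitions of Section~\ref{s1} and formula~\eqref{eq-bott}. In Section~\ref{s8} we identify $\HH_{st}$ with $\HH(\Omega^\infty\mathbf{z})$, using Theorem~\ref{th-stab} and~\eqref{eq-const}.

\section{K\"unneth prestacks and their deloopings}\label{s7}

For a prestack $Y$ and a functor $F$ from $\mathbf{Alg}$ to vector spaces, let $\iHom(Y,F)$ be the derived internal Hom. Its value on $A$ is the complex $\mathbf{R}\Hom(C_*(Y\times\Spec A;\C),F)$.

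\begin{defi}
A prestack $Y$ is {\em K\"unneth} if the external product
\[\HH(Y)\otimes\Omega^\bullet_A\otimes V\to H^*\big(\iHom(Y,\Omega^\bullet\otimes V)(A)\big)\]
is bijective in each weight, for every $A$ in $\mathbf{Alg}$ and every vector space $V$.
\end{defi}

\begin{lm}\label{lm-kun}
\begin{enumerate}
\item If a group $\Gamma$ of type $FP_\infty$ acts on an affine scheme $Y$ of finite type, then $Y_{h\Gamma}$ is K\"unneth.
\item If $Y$ and $Y'$ are K\"unneth, so is $Y\times Y'$, and $\HH(Y\times Y')=\HH(Y)\otimes\HH(Y')$.
\item The realisation of a simplicial object in K\"unneth prestacks is K\"unneth.
\item The colimit of a sequence of K\"unneth prestacks whose cohomology stabilises in each bidegree is K\"unneth.
\end{enumerate}
\end{lm}

\begin{proof}
The first point follows from $\Omega^\bullet_{A\otimes A'}=\Omega^\bullet_A\otimes\Omega^\bullet_{A'}$. For the second, choose cocycles representing a basis of $\HH(Y)$. They give a quasi-isomorphism of complexes of functors $\HH(Y)\otimes\Omega^\bullet\otimes V\to\iHom(Y,\Omega^\bullet\otimes V)$, to which we apply $\iHom(Y',-)$. The third point follows by comparing, in each weight, the first-quadrant spectral sequences of the realisation. The fourth follows from the Milnor exact sequence.
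\end{proof}

\begin{pr}\label{pr-loop}
Let $\mathbf{e}$ be a functor from $\mathbf{Alg}$ to connective spectra. Suppose that $Y=\Omega^\infty\mathbf{e}$ is K\"unneth and that $\HH^{0,0}(Y)=\C$. Then the cohomology suspension $W(\mathbf{e})\to\HH(Y)$ is an isomorphism onto the primitive elements, and $\HH(Y)$ is the free graded-commutative algebra on $W(\mathbf{e})$.
\end{pr}

\begin{proof}
Put $Y_m=\Omega^\infty\Sigma^m\mathbf{e}$. Then $Y_{m+1}$ is the realisation of the bar construction $[s]\mapsto Y_m^s$, so every $Y_m$ is K\"unneth by Lemma~\ref{lm-kun}. The Hopf algebra $\HH(Y_m)$ is connected, commutative and cocommutative. By the Milnor--Moore theorem, it is the free graded-commutative algebra $\Sym(\Pi_m)$ on its space $\Pi_m$ of primitive elements.

The spectral sequence of the bar construction is therefore
\[E_2^s=\mathrm{Cotor}^s_{\HH(Y_m)}(\C,\C)=\Sym^s(\Pi_m[-1])\ \Longrightarrow\ \HH(Y_{m+1}),\]
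where $[-1]$ raises $q$ by one and preserves the weight. Multiplication by $2$ on $\mathbf{e}$ acts by $2$ on $\Pi_m$, hence by $2^s$ on the column $E_2^s$. All differentials thus vanish, and the eigenspace for the eigenvalue $2$ in $\HH(Y_{m+1})$ is identified with the column $s=1$. This eigenspace is $\Pi_{m+1}$. So suspension gives isomorphisms $\Pi_{m+1}^{p,q+1}\simeq\Pi_m^{p,q}$.

In particular, $\Pi_m$ lies in total degrees at least $m+1$. For fixed $(p,q)$ and large $m$, the reduced cohomology of $Y_m$ in bidegree $(p,q+m)$ is therefore primitive, and suspension identifies it with $\Pi_0^{p,q}$. Since $\mathbf{e}$ is the colimit of the spectra $\Sigma^{-m}\Sigma^\infty Y_m$, we obtain $W(\mathbf{e})\simeq\Pi_0$.
\end{proof}

\begin{cor}\label{cor-torus}
For a torus $T$, the map $\Ext^*(T(-)\otimes_\Z\C[1],\Omega^\bullet)\to\HH(\bb T)$ is an isomorphism onto $\HH^{1,1}(\bb T)$.
\end{cor}

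\begin{proof}
Apply Proposition~\ref{pr-loop} to $A\mapsto\Sigma H(T(A))$. The prestack $\bb T$ is K\"unneth by Lemma~\ref{lm-kun}. By~\eqref{eq-bott}, its cohomology is the symmetric algebra on $\HH^{1,1}(\bb T)$, which is its space of primitives.
\end{proof}

\section{Group completion}\label{s8}

\subsection{The monoid of surfaces}

For a discrete group $\Lambda$, juxtaposition makes
\[M(\Lambda)=\coprod_{g\geq0}\Hom(\pi_1\Sigma_g,\Lambda)_{h\Gamma_{g,1}}\]
into a monoid. It is the nerve of a strict monoidal groupoid.

\begin{thm}[\cite{GMTW,GRW}]\label{th-grw}
There is an equivalence of loop spaces, natural in $\Lambda$,
\[\Omega\bb M(\Lambda)\simeq\Omega^\infty(\MT\wedge\bb\Lambda_+).\]
\end{thm}

Here is how to read this in the references. By the main theorem of \cite{GMTW}, the classifying space of the cobordism category of oriented surfaces with a map to $\bb\Lambda$ is naturally equivalent to $\Omega^{\infty-1}(\MT\wedge\bb\Lambda_+)$. Consider a circle with the constant map, and the monoid of its connected self-cobordisms that are standard along a fixed arc. Theorems~A and~B of \cite{GRW} say that the inclusion of this monoid identifies its classifying space with a component of that of the cobordism category. These theorems require $\bb\Lambda$ to be connected, but not simply connected. Cutting along the arc gives surfaces with one boundary circle, on which the map is constant. Their diffeomorphism groups have contractible components, and the space of based maps $\Sigma_g\to\bb\Lambda$ is equivalent to the set $\Hom(\pi_1\Sigma_g,\Lambda)$. Passing to fundamental groupoids therefore identifies this monoid with $M(\Lambda)$, naturally in $\Lambda$.

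From now on, $M=\coprod_gM_g$ denotes the prestack $A\mapsto M(G(A))$, so that $M_g=(S_g)_{h\Gamma_{g,1}}$. Let $Z=\Omega\bb M$ be its objectwise group completion. Let $M_\infty$ be the telescope of right multiplication by $\sigma$ on $M$; it carries a left action of $M$. The genus extends to maps from $Z$ and $M_\infty$ to $\Z$, and we write $Z^0$ and $M_\infty^0$ for the fibres over $0$. Theorem~\ref{th-grw}, applied to $G(A)$ and to the trivial group, gives $Z^0\simeq\Omega^\infty\mathbf{z}$.

By Theorem~\ref{th-stab} and Lemma~\ref{lm-kun}, the prestack $M_\infty^0$ is K\"unneth and $\HH(M_\infty^0)=\HH_{st}$.

\subsection{End of the proof of Theorem~\ref{th-ext}}

The telescope inverts only $\sigma$, while group completion inverts every element of $M(A)$. The next lemma shows that our coefficients do not detect the difference. Fix a weight $p$ and a vector space $V$. Put $F=\Omega^p\otimes V$ and $E=\iHom(M_\infty,F)$. Then $E$ is a right $M$-module.

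\begin{lm}\label{lm-invert}
For every $A$, each element of $\pi_0M(A)$ acts bijectively on $H^*(E(A))$.
\end{lm}

\begin{proof}
The K\"unneth property gives
\[H^q(E(A))=\prod_{n\in\Z}\ \bigoplus_{b=0}^p\HH_{st}^{p-b,q}\otimes\Omega^b_A\otimes V.\]
By Lemma~\ref{lm-central}, $\sigma$ acts by shifting the index $n$, hence bijectively. After multiplying by a power of $\sigma$, we need only consider $m\in S_h(A)$ with $h\geq4d+5$.

The action of $m$ on a class is obtained by pulling it back along $M_h\times M_g\to M_{h+g}$, for large $g$, and then applying $m^*:\HH(M_h)\to\Omega_A^\bullet$ to the first K\"unneth factor. The map $m^*$ kills classes of positive cohomological degree, and the terms of positive weight in $\HH(M_h)$ strictly increase $b$. The action therefore preserves the finite decreasing filtration by $b$, and only $\HH^{0,0}(M_h)$ contributes to the associated graded map. By~\eqref{eq-const}, this space consists of constants, on which $m$ and $\sigma^h$ take the same values. So $m$ acts on the associated graded space as $\sigma^h$ does, and it acts bijectively.
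\end{proof}

\begin{pr}\label{pr-gc}
The canonical map $M_\infty\to Z$ induces an equivalence $\iHom(Z,F)\to\iHom(M_\infty,F)$.
\end{pr}

\begin{proof}
We write $M$ and $Z$ also for their chain algebras, and all constructions are derived. Group completion is the derived localisation at all elements \cite{DK}. Thus, if $\pi_0M(A)$ acts invertibly on the homology of a right module $L(A)$ for every $A$, the map $L\to L\otimes_MZ$ is an objectwise equivalence.

This applies to $L=Z$, so the map $M\otimes_MZ\to Z\otimes_MZ$ is an equivalence. It also applies to $L=E$ by Lemma~\ref{lm-invert}, so $E$ is the restriction of a $Z$-module. By adjunction,
\[\iHom_M(Z,E)\to\iHom_M(M,E)=E\]
is an equivalence. This is the map obtained by applying $\iHom(-,F)$ to the map of two-sided bar constructions
\[\bb(M,M,M_\infty)\to\bb(Z,M,M_\infty).\]
The source is equivalent to $M_\infty$. The target is the telescope of right multiplication by $\sigma$ on $Z$, which is equivalent to $Z$.
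\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-ext}]
The map $M_\infty\to Z$ respects the genus, so Proposition~\ref{pr-gc} also holds for $M_\infty^0\to Z^0$, for every $p$ and $V$. Hence $Z^0\simeq\Omega^\infty\mathbf{z}$ is K\"unneth, and its cohomology algebra is $\HH_{st}$. We have $\HH_{st}^{0,0}=\C$ by~\eqref{eq-const}. Proposition~\ref{pr-loop} now gives the result.
\end{proof}

\end{document}
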